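\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amsfonts, amssymb, paralist}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\adele}{\mathbb{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
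\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\rA}{\mathrm{A}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\Spin}{\mathbf{Spin}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\vol}{vol}

\title{Abelian varieties and Selmer groups for stable\\ Vinberg $\theta$-representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

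\begin{document}

\maketitle

\begin{abstract}
To every stable Vinberg $\theta$-representation we attach, by a single construction, a family of isogenies whose kernels are the stabilizers of the stable vectors. Apart from one series of type $\rD$, where they are semi-Abelian, the varieties involved are Abelian, and their Selmer groups are parametrized by rational orbits that are integral away from a fixed set of primes. We also give a case-free method for cutting off the cusp in any stable $\theta$-representation of a semisimple group. Together these results bound the average number of irreducible Selmer elements over any number field. Applications include the $\bZ/4$-grading of $\rE_8$ and towers of Abelian varieties of unbounded dimension attached to trivectors in nine variables.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A general vector in $\bigwedge^3 \mathbf{C}^9$ determines an Abelian surface in $\bP^8$, and its stabilizer in $\SL_9/\mu_3$ is the $3$-torsion of that surface. Gruson and Sam \cite{GS} analyzed this correspondence, together with a simpler one for elliptic quintic curves. Both come from gradings of the Lie algebra $\rE_8$, so they concern $\theta$-representations in the sense of Vinberg \cite{vinberg}. Gruson, Sam and Weyman \cite{GSW} found Abelian varieties in several other $\theta$-representations by studying degeneracy loci in each of them. This raises the question of why a graded Lie algebra should produce Abelian varieties at all.

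The question also matters in arithmetic. Gross \cite{gross} observed that the representations used to count Selmer groups in \cite{BS2, BS5, BG} are $\theta$-representations. For trivectors, the arithmetic was developed by Rains--Sam \cite{RS} and Romano--Thorne \cite{RT}. For involutions of simply laced Lie algebras, Thorne \cite{thorne} and Laga \cite{laga} gave a uniform parametrization of $2$-Selmer groups, and Oller \cite{oller} treats involutions in types $\mathrm{B}$ and $\mathrm{C}$. For higher orders, Laga and Romano \cite{LR} classified the gradings in which a subregular slice gives a family of curves. Three exceptional gradings with nontrivial stabilizer escape their classification, and they leave open whether these parametrize anything. Counting the orbits has been less uniform still. The step known as cutting off the cusp has required a separate calculation with weights for each representation, and it is a hypothesis in the general framework of Bhargava--Shankar--Wang \cite{BSW}. Laga \cite[\S 1.4]{laga} asks for a uniform proof.

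In this article we address both problems. Let $(G,V)$ be the $\theta$-representation of a stable $\bZ/m$-grading of a simple Lie algebra, inner or outer, and let $b$ be the value of the invariants on a stable vector. Our results are as follows.
\begin{compactenum}[(1)]
\item There is an isogeny $\phi_b \colon A_b \to A'_b$ whose kernel is the stabilizer of that vector (Theorem~\ref{thm:abelian}). It depends on a discrete parameter. Infinitely many values of the parameter give Abelian varieties, unless the grading is of outer type ${}^2\rD_{2\ell}$, where we only obtain semi-Abelian varieties.
\item Rational points of $A'_b$ give rational orbits over any field of characteristic $0$ (Theorem~\ref{thm:rational}). In the Abelian case, Selmer elements give orbits which are integral away from a fixed set of primes (Theorem~\ref{thm:integral} and Corollary~\ref{cor:selmer}).
\item When $G$ is semisimple, the cusp contributes nothing to the count of irreducible orbits (Theorem~\ref{thm:count}). So over any number field, the weighted average number of irreducible Selmer elements is at most the Tamagawa number of $G$ times a product of local averages (Theorem~\ref{thm:average}).
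\end{compactenum}
This covers the three gradings left open in \cite{LR}. For example, $\Spin_{10} \times \SL_4$ acting on $16 \otimes 4$ parametrizes the $2$-Selmer groups of a family of Abelian surfaces. For trivectors we get Abelian varieties of dimension $4 \cdot 3^{j-1}$ for every $j \ge 1$. Their Selmer groups have average size at most $4$ outside a set of density zero, and the first of them is isogenous to the square of the surface in \cite{GS}. All of our averages are upper bounds; we do not prove matching lower bounds.

Two observations drive the proofs. The first is to let the invariant of highest degree of the ambient Lie algebra vary along a line, and to take torsors under the centralizers along this line. The second is that a regular semisimple element commutes with no nonzero nilpotent element, which turns out to be exactly the inequality needed in the cusp (Lemma~\ref{lem:key}).

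We borrow a number of ideas. Torsors under regular centralizers are the symmetries of the Hitchin fibration \cite{ngo}. Oblomkov and Yun \cite{OY} relate gradings to Hitchin fibrations on a stacky line, and Ho, Le Hung and Ng\^o \cite{HLN} use Hitchin fibrations for Selmer groups over function fields. Lines in the direction of the top invariant are those of the Lyashko--Looijenga map \cite{looijenga}. Extending bundles over a regular surface to get integral orbits comes from \cite{RT, laga}. The first case of Lemma~\ref{lem:key} is the transversality used in \cite{GKM} to show that Hessenberg varieties are smooth. The counting follows Bhargava's averaging method, in an adelic form close to \cite{poonen}.

The paper is organized as follows. \S\ref{sec:background} collects facts about stable gradings and N\'eron models, and \S\ref{sec:warmup} illustrates the construction with symmetric matrices. We construct the isogenies in \S\ref{sec:abelian}, the orbits in \S\ref{sec:orbits}, and count the orbits in \S\ref{sec:count}. In \S\ref{sec:examples} we give applications and compare our varieties with the classical ones.

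\subsection*{Notation and conventions}

\begin{compactitem}
\item $K$ is a field of characteristic $0$, with algebraic closure $\bar{K}$.
\item N\'eron models of tori are those of finite type.
\item An automorphism of a torus is {\bf elliptic} if it has finitely many fixed points.
\item Weights of a representation are counted with multiplicity, and $x_+ = \max(x,0)$.
\item The Selmer group $\Sel(\phi)$ of an isogeny $\phi \colon A \to A'$ over a number field consists of the classes in $\rH^1(K; \ker \phi)$ that come from $A'(K_\fp)$ at every place $\fp$.
\end{compactitem}

\section{Background} \label{sec:background}

\subsection{Stable $\theta$-representations}

Let $H$ be a pinned, simply connected, absolutely almost simple group over $\bQ$ of rank $r$. Write $\fh$ for its Lie algebra, $T$ for its maximal torus, $\ft$ for the Lie algebra of $T$, $W$ for the Weyl group and $\Lambda$ for the coroot lattice. Let $d_1 \le \dots \le d_r = h$ be the degrees of $W$. The Coxeter number $h$ occurs only once.

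Let $\sigma$ be an action of $\mu_m$ on $H$ preserving the pinning. We take $H$ to be split, except when $\sigma$ is triality, in which case $H$ is quasi-split and splits over $\bQ(\mu_3)$. Put
\[
\theta(\zeta) = \Ad \check\rho(\zeta) \circ \sigma(\zeta),
\]
where $\check\rho$ is half the sum of the positive coroots. This gives a grading $\fh = \bigoplus_{i \in \bZ/m} \fh_i$. The group $G = H^\theta$ is split, connected and reductive. It has Lie algebra $\fg = \fh_0$ and acts on $V = \fh_1$, and the Killing form identifies $V^*$ with $\fh_{-1}$.

A vector is {\bf stable} if its orbit is closed and its stabilizer is finite. We assume throughout that $V$ contains stable vectors; they are then the elements of $V$ that are regular semisimple in $\fh$. Over an algebraically closed field of characteristic $0$, every grading with stable vectors has the above form \cite[\S 5.3]{RLYG}. See \cite[\S 2]{LR} for the forms over $\bQ$.

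Let $(e, 2\check\rho, e_-)$ be the principal $\mathfrak{sl}_2$-triple of the pinning, let $\fc$ be the centralizer of $e_-$ in $\fh$, and put $\kappa(c) = e + c$ for $c \in \fc$. By \cite{kostant63}, the map $\kappa$ identifies $\fc$ with $\fh /\!\!/ H = \ft/W$, and $\fh = \fc \oplus [\fh, \kappa(c)]$ for all $c$. The groups $\bG_m$ and $\mu_m$ act linearly on $\fc$ by
\begin{equation} \label{eqn:actions}
\kappa(t \cdot c) = t \Ad \check\rho(t)^{-1} \kappa(c), \qquad \kappa(\zeta * c) = \zeta^{-1} \theta(\zeta) \kappa(c).
\end{equation}
The weights of $\bG_m$ are $d_1, \dots, d_r$. Fix a nonzero lowest root vector $E$; it spans the line of weight $h$. The element $\kappa(E)$ is regular semisimple, and is conjugate to an eigenvector of a Coxeter element for a primitive $h$th root of unity \cite{kostant59}.

Let $B \subset \fc$ be the subspace fixed by $\mu_m$. Then $\kappa$ identifies $B$ with $V /\!\!/ G$ \cite{panyushev}. Let $\Delta$ be the product of all roots, viewed as a function on $\fc$, and let $B^s = B \setminus \{\Delta = 0\}$. For $b \in B^s(K)$, the fiber $V_b$ is a single geometric orbit. If $Z_b$ is the stabilizer of $\kappa(b)$ in $G$, then
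\begin{equation} \label{eqn:AIT}
G(K) \backslash V_b(K) = \ker \big( \rH^1(K; Z_b) \to \rH^1(K; G) \big).
\end{equation}

\subsection{Regular centralizers and N\'eron models} \label{ss:neron}

Let $J \to \fc$ be the centralizer of $\kappa$ in $H$. It is a smooth affine commutative group scheme, and its Lie algebra has a basis given by the gradients of the basic invariants \cite[\S 2]{ngo}. Where $\Delta \ne 0$, it is the twist of $T$ by the $W$-cover $\ft \to \fc$. The automorphism $\theta(\zeta)$ maps $J_c$ to $J_{\zeta * c}$. For $b \in B^s$ it is elliptic on $J_b$ when $\zeta$ is primitive, and $Z_b = J_b^\theta$.

We use the following description of N\'eron models \cite{edixhoven}. Suppose that a torus over the fraction field of a discrete valuation ring $\cO$ extends to a torus $T'$ over a totally and tamely ramified extension $\cO'$ with group $I = \mu_N$. Then its N\'eron model is the group of $I$-invariants in the Weil restriction of $T'$. Reduction maps the special fiber of the model onto the $I$-invariants of the special fiber of $T'$, with connected unipotent kernel.

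\section{Warmup: Symmetric matrices} \label{sec:warmup}

This section is only motivation. Take $H = \SL_{2g+1}$ and $m = 2$. Then $G = \SO_{2g+1}$ acts on the space $V$ of traceless self-adjoint operators, and $b$ is a characteristic polynomial $f(x)$. The invariant of highest degree is the constant term. For an even integer $n$, let this term vary to get the curve
\[
C_n \colon f(x) = w^n,
\]
which has the involution $\iota(x,w) = (x,-w)$.

A line bundle on $C_n$ is the same as a vector bundle on the $w$-line with an operator $x$ whose characteristic polynomial is $f(x) - w^n$. If the line bundle is dual to its pullback by $\iota$, then the vector bundle gets a form which is Hermitian for $w \mapsto -w$, and $x$ is self-adjoint. At $w = 0$ a Hermitian form is a quadratic form. So a point of the Prym variety of $\iota$ gives a self-adjoint operator with characteristic polynomial $f$. For $n = 2$ this is the setting of \cite{BG}.

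For a general grading, we replace line bundles on $C_n$ by torsors under $J$, and the involution by $\mu_m$. Two things then need proof: that the analogue of the quadratic space is split, and that the operator can be made integral. Both are controlled by what happens at $w = \infty$.

\section{The Abelian varieties of a stable grading} \label{sec:abelian}

\subsection{Lines in the direction of the top invariant}

In this subsection $K$ is algebraically closed. Fix $b \in \fc(K)$, and pull back $\ft \to \fc$ along the line $t \mapsto b + tE$. Let $Y_0 \to \bA^1$ be a component of the normalization. For $y \in Y_0$, let $R_y$ be the set of roots vanishing on the image of $y$ in $\ft$, and let $\gamma_y \in W(R_y)$ be the local monodromy.

\begin{lemma} \label{lem:line}
\begin{compactenum}[\rm (a)]
\item Each $\gamma_y$ is a Coxeter element of $W(R_y)$. Taking one point $y$ above each branch point, we have $\sum \rank R_y = r$.
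\item The coroots of all the systems $R_y$, for $y \in Y_0$, generate $\Lambda$.
\item The restriction of $J$ to the line is the N\'eron model of its generic fiber.
\end{compactenum}
\end{lemma}

\begin{proof}
(a) The function $\Delta$ has weight $rh$ and $\Delta(E) \ne 0$. So it contains the $r$th power of the coordinate of weight $h$, and each of its other monomials has more than $r$ factors. Hence $\Delta$ vanishes to order at least $r$ along any arc $c(\epsilon)$ through the origin of $\fc$. If the order is exactly $r$, then the coordinate of weight $h$ vanishes to order $1$. In that case $\epsilon^{-1/h} \cdot c(\epsilon)$ tends to a nonzero multiple of $E$, so the monodromy of the arc is a Coxeter element. In the same way, $\Delta(b+tE)$ has degree $r$ in $t$, and the monodromy at $t = \infty$ is a Coxeter element $\gamma_\infty$, because $t^{-1/h} \cdot (b+tE)$ tends to $E$.

The map $\ft/W(R_y) \to \fc$ is \'etale at the image of $y$, so the remarks on arcs apply to each irreducible factor of $R_y$. If $\delta_y$ is the order of $\Delta(b+tE)$ at the point below $y$, we get
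\[
\rank(1-\gamma_y) \le \rank R_y \le \delta_y.
\]
For a suitable choice of one $y$ above each branch point, the product of the $\gamma_y$ is $\gamma_\infty^{-1}$. Therefore
\[
r = \rank(1-\gamma_\infty) \le \sum \rank(1-\gamma_y) \le \sum \delta_y = r.
\]
So all of these inequalities are equalities, and (a) follows.

(b) Let $\Lambda'$ be the lattice generated by these coroots and let $\check{P}$ be the coweight lattice. The element $\gamma_\infty$ is a product of reflections in roots of the systems $R_y$, so $(1-\gamma_\infty)\check{P} \subset \Lambda'$. For a Coxeter element we have $(1-\gamma_\infty)\check{P} = \Lambda$.

(c) We work over the completed local ring $\cO$ at a branch point, and write $\cO'$ for the completed local ring at $y$. Consider the canonical map from $J$ to the N\'eron model. We compare Lie algebras inside $\ft \otimes \cO'$, as in \cite[\S\S 3.7--3.8]{ngo}. The determinant of the gradients of the invariants is the product of the positive roots, which has valuation $\delta_y/2$. The determinant of a basis of $(\ft \otimes \cO')^{\gamma_y}$ has valuation $\rank(1-\gamma_y)/2$, since the eigenvalues of $\gamma_y$ are closed under inversion. These numbers are equal, so the map is \'etale. It is an isomorphism on generic fibers, and hence an open immersion.

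By \S\ref{ss:neron}, it remains to lift each element of $T^{\gamma_y}$ to $J(\cO)$. Since $H$ is simply connected and $\gamma_y$ is a Coxeter element of $W(R_y)$, the lattice $(1-\gamma_y)X^*(T)$ is spanned by $R_y$. So $T^{\gamma_y}$ is the center of the Levi subgroup with roots $R_y$. By Hensel's lemma, $\kappa(b+tE)$ is $H(\cO)$-conjugate into the Lie algebra of this Levi subgroup, so this center lies in $J(\cO)$.
\end{proof}

\subsection{The construction} \label{ss:construction}

Call a pair $(a,n)$, with $a \in (\bZ/m)^\times$ and $n \ge 1$, {\bf admissible} if $\zeta * E = \zeta^{an} E$ for all $\zeta \in \mu_m$. For an inner grading this says that $an \equiv -h \pmod m$. Fix an admissible pair and $b \in B^s(K)$. Let $\mu_m$ act on the $w$-line by $w \mapsto \zeta^a w$, with quotient $\pi(w) = u = w^m$. The map
\[
c_b(w) = b + w^n E
\]
is $\mu_m$-equivariant, so we get smooth affine group schemes on the $u$-line
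\[
(\pi_* c_b^* J)^{\mu_m} \subset \cG = (\pi_* H)^{\mu_m}.
\]
Let $\cT_b$ be the generic fiber of the first one. It is a torus over $K(u)$. By Lemma~\ref{lem:line}(c) for $u \ne 0$ and by \S\ref{ss:neron} for $u=0$, the group $(\pi_* c_b^* J)^{\mu_m}$ is the N\'eron model of $\cT_b$. Evaluation at $w=0$ identifies its group of components at $u = 0$ with $Z_b$.

Near infinity, put $w = s^{-h}$. Then $s^n \cdot c_b(w) = E + s^n \cdot b$. So by \eqref{eqn:actions}, conjugation by $\check\rho(s^{-n})$ identifies the pullback of $\cT_b$ with
\begin{equation} \label{eqn:infinity}
T_\infty = J_{E + s^n \cdot b},
\end{equation}
which is a torus near $s = 0$. The group of the cover $s \mapsto u$ is $\mu_{hm}$. A generator $\eta$ acts on the fiber $J_E$ of $T_\infty$ by
\begin{equation} \label{eqn:vartheta}
\vartheta = \Ad \check\rho(\xi) \circ \sigma(\zeta), \qquad \text{where } \zeta \in \mu_m,\quad \zeta^a = \eta^{-h}, \quad \xi = \zeta \eta^{-n}.
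\end{equation}
This does not depend on $b$. We call $(a,n)$ {\bf elliptic} if $\vartheta$ is elliptic on $J_E$.

\begin{lemma} \label{lem:elliptic}
Suppose that $\sigma(\zeta)$ multiplies the basic invariant of degree $d_i$ by $\varepsilon_i$. Then the eigenvalues of $\vartheta$ on the Lie algebra of $J_E$ are $\varepsilon_i \xi^{1-d_i}$. There are infinitely many elliptic pairs, unless $H$ has type $\rD_{2\ell}$ and the image of $\sigma$ has order $2$.
\end{lemma}

\begin{proof}
The automorphism $\vartheta$ multiplies $\kappa(E)$ by $\xi$. The differentials of the basic invariants at $\kappa(E)$ form a basis for the dual of its centralizer, which gives the eigenvalues, as in \cite{springer}.

Take $a=1$. As $n$ runs through the admissible values, $\xi = \eta^{-h-n}$ runs periodically through all solutions of $\xi^h = \varepsilon_r$. If $\sigma$ is trivial or is triality, we take $\xi$ of order $h$. In the remaining cases, of type $\rA$, $\rD_{2\ell+1}$ or $\rE_6$, we have $\varepsilon_i = (-1)^{d_i}$, and $\xi = -1$ makes every eigenvalue equal to $-1$.
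\end{proof}

Inside the N\'eron model of $\cT_b$ over $\bP^1$, let $\cJ'_b$ be the subsheaf of sections that are trivial at $s=0$. Let $\cJ_b \subset \cJ'_b$ be the subsheaf of sections that are also trivial at $w = 0$. Both are smooth affine group schemes over $\bP^1$, and their fibers at $\infty$ are connected and unipotent. We define
\[
A_b = \{ \cJ_b\text{-torsors on } \bP^1 \}, \qquad A'_b = \{ \cJ'_b\text{-torsors on } \bP^1 \},
\]
and let $\phi_b \colon A_b \to A'_b$ be extension of structure group.

\begin{theorem} \label{thm:abelian}
For $b \in B^s(K)$, the map $\phi_b$ is an isogeny of semi-Abelian varieties over $K$ with kernel $Z_b$. If $(a,n)$ is elliptic, then $A_b$ and $A'_b$ are Abelian varieties of dimension $nr/2m$.
\end{theorem}

\begin{proof}
Both are smooth algebraic stacks, locally of finite type \cite[Proposition 1]{heinloth}. Over $\bar{K}$, pull back $\ft \to \fc$ to the $s$-line, and let $Y$ be the smooth projective model of a component. Then $Y \to \bP^1$ is Galois, say with group $\Gamma$, and the pullback of $\cT_b$ to $Y$ is $T$. A global section of $\cJ'_b$ gives a morphism $Y \to T$ which is trivial above $\infty$, and hence is trivial. So our torsors have no nontrivial automorphisms, and $A_b$ and $A'_b$ are smooth commutative group schemes over $K$.

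The quotient $\cJ'_b/\cJ_b$ is $Z_b$, supported at $u=0$. So the fiber of $\phi_b$ over a torsor $P$ is the $Z_b$-torsor induced by the fiber of $P$ at $u = 0$. In particular, $\phi_b$ is surjective with kernel $Z_b$.

For the rest we may assume that $K = \bar{K}$. Let $\Pic_\infty(Y)$ be the group of line bundles on $Y$ trivialized at the points above $\infty$. The norm of $Y \to \bP^1$ defines a homomorphism
\[
\mathrm{Nm} \colon \Lambda \otimes \Pic_\infty(Y) \to A_b.
\]
No condition is needed above $u=0$, because the norm from $T$ to the finite group $Z_b$ is trivial.

The field $K(u)$ and its completions have cohomological dimension $1$. So every $\cJ_b$-torsor is generically trivial, and is obtained from the trivial torsor by modifications at finitely many points by local points of $\cT_b$. For the same reason, each such local point is a norm from $Y$. Hence $\mathrm{Nm}$ is surjective.

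The group of components of $\Lambda \otimes \Pic_\infty(Y)$ is $\Lambda$. Let $y \in Y$ lie above a point $u \ne 0, \infty$, and let $\check\alpha$ be a coroot of $R_y$. By Lemma~\ref{lem:line}(a), the sum of the conjugates of $\check\alpha$ under $\gamma_y$ is zero. So if $\varpi$ is a uniformizer at $y$, then the norm of $\check\alpha(\varpi)$ has valuation zero, and is a section of the N\'eron model. This means that $\check\alpha \otimes \cO(y)$ lies in the kernel of $\mathrm{Nm}$. By Lemma~\ref{lem:line}(b), the kernel meets every component. Thus $A_b$ is a quotient of the semi-Abelian variety $\Lambda \otimes \Pic^0_\infty(Y)$.

Now suppose that $\vartheta$ is elliptic. Then the norm from $T$ to its $\vartheta$-invariants is also trivial, so $\mathrm{Nm}$ does not depend on the trivializations above $\infty$. So $A_b$ is a quotient of $\Lambda \otimes \Jac(Y)$, and is an Abelian variety. The norm and pullback to $Y$ show that it is isogenous to the identity component of $(\Lambda \otimes \Jac(Y))^\Gamma$. Since $\Lambda^\Gamma = 0$, the Euler characteristic formula gives
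\[
2 \dim A_b = \dim \big( \Lambda \otimes \rH^1(Y; \bQ_\ell) \big)^\Gamma = -2r + \sum_{u \in \bP^1} \rank(1 - \gamma_u),
\]
where $\gamma_u$ is the local monodromy. The points $0$ and $\infty$ contribute $r$ each. By Lemma~\ref{lem:line}(a), the other points contribute $nr/m$ in total.
\end{proof}

\begin{remark} \label{rmk:family}
The groups $\cJ_b$ and $\cJ'_b$ are defined in a family over $B^s$, by $c_b^*J$ and \eqref{eqn:infinity}. So in the elliptic case there is a dense open subset of $B^s$ over which the $\phi_b$ are the fibers of an isogeny of Abelian schemes. Also, a vector $v \in V_b(K)$ has a class in $\rH^1(K; Z_b)$ by \eqref{eqn:AIT}, so it determines a torsor under $A_b$. This plays the role of the degeneracy loci in \cite{GSW}.
\end{remark}

\begin{proposition} \label{prop:endo}
Suppose that $m$ is prime, that $E \in B$, and that $(a,n)$ is elliptic with $n = m^j$. If $K$ contains a primitive $n$th root of unity $\zeta_n$, then $\bZ[\zeta_n]$ acts on $A_b$ and $\ker \phi_b = A_b[1-\zeta_n]$.
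\end{proposition}

\begin{proof}
The map $c_b$ is invariant under $w \mapsto \zeta_n w$. This rotation acts on $\cJ_b$ and $\cJ'_b$, and hence on $A_b$. It fixes $Z_b$ pointwise. Since $c_b$ takes values in $B$, the automorphism $\theta$ acts on $\cT_b$, and the rotation $\zeta_n^{n/m}$ acts as a nontrivial power of $\theta$. As $\theta$ is elliptic of prime order, $1 + \theta + \dots + \theta^{m-1} = 0$ on $\cT_b$. So the action factors through $\bZ[\zeta_n]$.

By Theorem~\ref{thm:abelian}, the homology of $A_b$ has rank $r/(m-1)$ over this ring. Hence $1-\zeta_n$ has degree $m^{r/(m-1)} = \det(1-\theta \mid \Lambda)$, which is the order of $Z_b$.
\end{proof}

\section{Rational and integral orbits} \label{sec:orbits}

Let $P \in A'_b(K)$, and let $\delta(P) \in \rH^1(K; Z_b)$ be the class of $\phi_b^{-1}(P)$. Extending the structure group of $P$ gives a $\cG$-torsor on the $u$-line, and hence a $\mu_m$-equivariant $H$-torsor $\cE$ on the $w$-line. Since $J$ centralizes $\kappa$, the adjoint bundle of $\cE$ has a section $\psi$ with invariants $c_b(w)$, which has degree $1$ for the grading. The $\mu_m$-fixed points of the fiber $\cE_0$ form the $G$-torsor induced by $\delta(P)$. A trivialization of this $G$-torsor turns $\psi(0)$ into a vector of $V_b(K)$ with class $\delta(P)$.

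\begin{theorem} \label{thm:rational}
For every admissible pair and every $b \in B^s(K)$, the map $\delta$ induces an injection
\[
A'_b(K) / \phi_b(A_b(K)) \to G(K) \backslash V_b(K).
\]
\end{theorem}

\begin{proof}
By \eqref{eqn:AIT}, we must show that the above $G$-torsor is trivial. The fiber of $\cJ'_b$ at $\infty$ is connected and unipotent, so $P$ is trivial over $K[[1/u]]$. Hence our $\cG$-torsor is trivial over $K((1/u))$.

For a possibly disconnected reductive group $M$ over $K$, the map $\rH^1(K[u^{\pm 1}]; M) \to \rH^1(K((1/u)); M)$ is bijective \cite[\S 2]{CGP}. Over $K[u^{\pm 1}]$, a $\cG$-torsor is a lift of the $\mu_m$-torsor $\pi$ to $M = H \rtimes \mu_m$, and every automorphism of $\pi$ extends to the trivial lift. So our $\cG$-torsor is trivial over $K[u^{\pm 1}]$, and hence over $L = K((u))$.

It remains to deduce that it is trivial over $K[[u]]$. Let $L'$ be the maximal unramified extension of $L$, with ring of integers $\cO'$. The group $\cG(\cO')$ is the stabilizer of a point $x$ in the building of $\cG$ over $L'$, and $x$ is fixed by the Galois group. Our torsor is given by a cocycle $\tau \mapsto g^{-1} \tau(g) \in \cG(\cO')$ with $g \in \cG(L')$. So $gx$ is also fixed by the Galois group, and both points lie in the building over $L$.

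The group $\cG(L)$ is transitive on the alcoves of that building \cite{BT}. After multiplying $g$ on the left by an element of $\cG(L)$, we may assume that $x$ and $gx$ lie in one closed alcove over $L$, and hence in one closed alcove over $L'$. Since $\cG_L$ is simply connected, a closed alcove is a strict fundamental domain for $\cG(L')$. So $gx = x$, which means that $g \in \cG(\cO')$ and the cocycle is trivial.
\end{proof}

We call the orbits in the image {\bf soluble}. Fix lattices in $V$ and $B$.

\begin{theorem} \label{thm:integral}
Let $(a,n)$ be elliptic. There is an integer $N \ge 1$ with the following property. If $K$ is a finite extension of $\bQ_p$ with $p \nmid N$ and ring of integers $\cO$, and $b \in B(\cO) \cap B^s(K)$, then every soluble orbit in $V_b(K)$ meets $V(\cO)$.
\end{theorem}

\begin{proof}
Choose $N$ divisible by $hm$ so that $H$, $\theta$, $G$, $\kappa$ and $J$ have their usual properties over $\bZ[1/N]$, and so that $\Delta(E)$ is a unit. Over $\bQ$, the $H$-orbit of the trivial cocycle is open and closed in the scheme of cocycles $\mu_m \to H$, and the orbit map is a $G$-torsor. We enlarge $N$ so that this also holds over $\bZ[1/N]$.

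Let $k$ be the residue field and $\varpi$ a uniformizer. Let $\cO_\varpi \subset K(u)$ be the local ring of $\bA^1_\cO$ at the generic point of the special fiber. The polynomial $\Delta(c_b(w))$ has unit leading coefficient, so $\cT_b$ extends to a torus over $\cO_\varpi$. Let $P \in A'_b(K)$. We claim that its generic fiber extends to a torsor over $\cO_\varpi$.

The obstruction is the class $\partial \in \rH^1(k(u); \Lambda)$ obtained by taking the $\varpi$-adic valuation of a cocycle. The inertia group at $u = \infty$ acts on $\Lambda$ through $\vartheta$, so it has no nonzero invariants. Hence, for this inertia group and for the whole Galois group of $k(u)$, the first cohomology of $\Lambda$ is the group of invariants in $\Lambda \otimes \bQ/\bZ$. In particular, restriction to the inertia group is injective, and it suffices to show that $\partial$ vanishes there.

Let $\cO'$ be the completed maximal unramified extension of $\cO$, and put $R = \cO'[[s]]$ and $I = \mu_{hm}(\cO')$. Since $\Delta(E)$ is a unit, \eqref{eqn:infinity} defines a split torus $T_\infty$ over $R$. The pullback of $P$ to $R[1/\varpi]$ gives an $I$-equivariant $T_\infty$-torsor. By the definition of $\cJ'_b$, its fiber at $s=0$ is equivariantly trivial. The ring $R[1/\varpi]$ is factorial, so this torsor is given by a cocycle
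\[
I \to T_\infty(R[1/\varpi]) = \Lambda \otimes (\varpi^{\bZ} \times R^\times).
\]
The $\varpi$-adic valuation of this cocycle represents the restriction of $\partial$. Setting $s=0$ does not change the valuation, and it turns the cocycle into a coboundary. This proves the claim.

So the equivariant pair $(\cE, \psi)$ extends to the $w$-line over $\cO$ minus finitely many closed points. On a regular surface, a torsor under a reductive group extends uniquely across closed points \cite[Th\'eor\`eme 6.13]{CTS}. The $\mu_m$-action and the section $\psi$ then extend by normality. By our choice of $N$, the fixed points of $\cE_0$ form a $G$-torsor over $\cO$, since they do over $K$. This torsor is trivial by Lang's theorem, and $\psi(0)$ gives the required vector in $V(\cO)$.
\end{proof}

\begin{corollary} \label{cor:selmer}
Let $(a,n)$ be elliptic, let $K$ be a number field, and let $b \in B(\cO_K) \cap B^s(K)$. Then $\Sel(\phi_b)$ is in bijection with the set of everywhere locally soluble $G(K)$-orbits in $V_b(K)$. For each finite place $\fp \nmid N$, the $G(K_\fp)$-orbit of such a vector meets $V(\cO_\fp)$.
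\end{corollary}

\begin{proof}
By Theorem~\ref{thm:rational}, the image of a Selmer class in $\rH^1(K; G)$ is locally trivial. It is trivial by the Hasse principle for split reductive groups \cite{sansuc}. Now use \eqref{eqn:AIT} and Theorem~\ref{thm:integral}.
\end{proof}

\section{Counting orbits} \label{sec:count}

In this section $G$ is semisimple, and $K$ is a number field of degree $d$ with ring of adeles $\adele$. We use Tamagawa measures on adelic groups, and write $\tau(G)$ for the Tamagawa number.

\subsection{An inequality for weights}

Fix a split maximal torus of $G$ and a set of positive roots. Let $\lambda$ be a real cocharacter of this torus. For a representation $M$, let $M_{>x}$ be the sum of the weight spaces $M_\alpha$ with $\alpha(\lambda) > x$, and define $M_{\ge x}$ similarly. Let $P_\lambda \subset G$ be the parabolic subgroup with Lie algebra $\fg_{\ge 0}$. It preserves the subspace $V_\lambda = V_{\ge -1}$. Define
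\[
F(\lambda) = \sum_{\beta} \beta(\lambda)_+ - \sum_{\alpha} (-1-\alpha(\lambda))_+,
\]
where $\beta$ runs over the roots of $G$ and $\alpha$ runs over the weights of $V$.

\begin{definition}
A nonzero $\lambda$ is {\bf critical} if $\codim V_\lambda = \dim G/P_\lambda$. A stable vector in $V(K)$ is {\bf reducible} if its $G(K)$-orbit meets $V_\lambda$ for some critical $\lambda$, and is {\bf irreducible} otherwise.
\end{definition}

For example, a binary quartic form is reducible in this sense if and only if it has a rational linear factor.

\begin{lemma} \label{lem:key}
Suppose that $V_\lambda$ contains a stable vector $v$. Then for all $x \ge 0$, the map
\[
\ad v \colon (V^*)_{>x+1} \to \fg_{>x}
\]
is injective. Hence $F(\lambda) \ge 0$, and if $F(\lambda) = 0$ then $\lambda$ is zero or critical.
\end{lemma}

\begin{proof}
The bracket with $v$ maps $V^* = \fh_{-1}$ to $\fg$ and lowers $\lambda$-weights by at most $1$. An element of the kernel commutes with the regular semisimple element $v$, so it is semisimple. It also lies in $\fh_{>0}$, so it is nilpotent. Hence it is zero. We have
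\[
F(\lambda) = \int_0^\infty \big( \dim \fg_{>x} - \dim (V^*)_{>x+1} \big) \, dx.
\]
The integrand is a nonnegative step function, continuous on the right. If the integral vanishes, then so does the value of the integrand at $x=0$, which is $\dim G/P_\lambda - \codim V_\lambda$.
\end{proof}

\begin{lemma} \label{lem:hessenberg}
If $\lambda$ is critical, then
\[
Y_\lambda = \{ (b, gP_\lambda) \in B^s \times G/P_\lambda \mid g^{-1}\kappa(b) \in V_\lambda \}
\]
is finite and \'etale over $B^s$. The orbit in $V_b(K)$ with class $z \in \rH^1(K;Z_b)$ meets $V_\lambda$ if and only if the twist of the fiber $Y_{\lambda,b}$ by $z$ has a rational point.
\end{lemma}

\begin{proof}
Each fiber is the zero locus of a section of a vector bundle of rank $\dim G/P_\lambda$. Its derivative at a zero is the map $\ad v \colon \fg/\fg_{\ge 0} \to V/V_\lambda$, where $v = g^{-1}\kappa(b)$. This is dual to the case $x=0$ of Lemma~\ref{lem:key}, so it is an isomorphism. The twist by $z$ is the corresponding zero locus for a vector with class $z$. Finally, $G(K)$ is transitive on $(G/P_\lambda)(K)$.
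\end{proof}

\subsection{Cutting off the cusp}

A real number $X > 0$ acts on $V(\adele)$ by scaling the Archimedean components.

\begin{theorem} \label{thm:count}
Let $\Phi \ge 0$ be a continuous function of compact support on $V(\adele)$, and put
\[
\Theta_X(g) = \sum_{v \in V(K) \text{ irreducible}} \Phi(X^{-1} g^{-1} v).
\]
Then
\[
\limsup_{X \to \infty} X^{-d \dim V} \int_{G(K) \backslash G(\adele)} \Theta_X(g) \, dg \le \tau(G) \int_{V(\adele)} \Phi.
\]
\end{theorem}

\begin{proof}
Let $A^+$ be the set of positive real points $t$ of the torus with $\beta(t) \ge 1$ for all $\beta > 0$, embedded diagonally at the Archimedean places. By reduction theory \cite{borel}, there is a compact set $C \subset G(\adele)$ with $G(\adele) = G(K) A^+ C$. Moreover, the integral of $\Theta_X$ over the image of $\{t \in A^+ \mid \|\log t\| \ge R\} \cdot C$ is at most a constant times
\begin{equation} \label{eqn:siegel}
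\int_{t \in A^+,\ \|\log t\| \ge R - O(1)} \ \sup_{c \in C'} \Theta_X(tc) \prod_{\beta > 0} \beta(t)^{-d} \, d^\times t,
\end{equation}
for a larger compact set $C'$.

A vector $v$ that contributes to $\Theta_X(tc)$ lies in a fixed lattice, and its weight components satisfy $|v_\alpha| \ll X \alpha(t)$ at each Archimedean place. So there is a constant multiple $X_1$ of $X$ such that $v_\alpha = 0$ whenever $X_1 \alpha(t) < 1$. Write $t = X_1^\lambda$, with $\lambda$ dominant. Then $v \in V_\lambda$, and the number of possible $v$ is $\ll \prod_\alpha \max(1, X_1\alpha(t))^d$. The weights of $V$ sum to zero because $G$ is semisimple. Hence the integrand of \eqref{eqn:siegel} is
\[
\ll X_1^{d(\dim V - F(\lambda))}.
\]

Suppose that an irreducible vector $v$ does contribute. Consider the polyhedron
\[
\Pi = \{ \lambda' \text{ dominant} \mid v \in V_{\lambda'} \},
\]
which contains $\lambda$. It depends only on the set of $\alpha$ with $v_\alpha \ne 0$, so only finitely many polyhedra occur. It is bounded: otherwise there would be a nonzero cocharacter which is nonnegative on all of these $\alpha$, contradicting the stability of $v$. Since $v$ is irreducible, $\Pi$ contains no critical point, so $F > 0$ on $\Pi \setminus \{0\}$ by Lemma~\ref{lem:key}. As $F$ is piecewise linear, we get $F(\lambda) \ge \epsilon \|\lambda\|$ for a constant $\epsilon > 0$ independent of $v$.

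So the integrand of \eqref{eqn:siegel} is $\ll X^{d \dim V} \exp(-\epsilon \|\log t\|)$. Hence \eqref{eqn:siegel}, divided by $X^{d \dim V}$, tends to $0$ as $R \to \infty$, uniformly in large $X$. For $g$ in a compact set, the Riemann sums $X^{-d\dim V} \sum_{v \in V(K)} \Phi(X^{-1}g^{-1}v)$ converge uniformly to $\int \Phi$. This finishes the proof.
\end{proof}

\subsection{Averages of Selmer groups}

The map $G \times B \to V$ given by $(g,b) \mapsto g\kappa(b)$ is \'etale, because $V = B \oplus [\fg, \kappa(b)]$ and the dimensions agree. Since $G$ is semisimple, its Jacobian is constant, and we normalize our volume forms over $\bQ$ so that this constant is $1$. By homogeneity, the weights of $\bG_m$ on $B$ sum to $\dim V$. For a function $\Phi$ on $V(K_\fp)$, put $I_\Phi(v) = \int_{G(K_\fp)} \Phi(g^{-1}v) \, dg$. Then
\begin{equation} \label{eqn:jacobian}
\int_{V(K_\fp)} \Phi = \int_{B^s(K_\fp)} \frac{1}{\# Z_b(K_\fp)} \sum_{v \in G(K_\fp) \backslash V_b(K_\fp)} I_\Phi(v) \, db.
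\end{equation}

\begin{lemma} \label{lem:compact}
For every place $\fp$ and compact set $\Omega \subset B(K_\fp)$, there is a compact subset of $V(K_\fp)$ which meets every stable $G(K_\fp)$-orbit with invariants in $\Omega$.
\end{lemma}

\begin{proof}
In each such orbit choose a vector whose norm is at most twice the infimum. If these vectors were unbounded, then after rescaling, a sequence of them would converge to a nonzero nilpotent vector $v$ with $\|gv\| \ge \|v\|/2$ for all $g \in G(K_\fp)$. But the graded Jacobson--Morozov theorem \cite[\S 2.1]{LR} gives a cocharacter of $G$ over $K_\fp$ which contracts $v$ to $0$.
\end{proof}

Fix an elliptic pair $(a,n)$. We treat the Archimedean places together as one place $\infty$. Let $\Omega_\infty \subset B(K \otimes \bR)$ be a compact set of positive measure whose boundary has measure zero, and put $\Omega_\fp = B(\cO_\fp)$ for finite $\fp$. Averages are taken over
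\[
\cF(X) = B^s(K) \cap B(\cO_K) \cap X \cdot \Omega_\infty
\]
as $X \to \infty$. This includes the usual ordering by height. Let $c_\fp$ be the average over $\Omega_\fp$ of
\[
c_\fp(b) = \frac{\# \big( A'_b(K_\fp)/\phi_b(A_b(K_\fp)) \big)}{\# Z_b(K_\fp)}.
\]
Let $\Sel^{\rm irr}(\phi_b)$ be the set of Selmer classes whose orbit is irreducible.

\begin{theorem} \label{thm:average}
The product $\prod_\fp c_\fp$ has a finite limit, and
\[
\limsup_{X \to \infty} \frac{1}{\#\cF(X)} \sum_{b \in \cF(X)} \frac{\#\Sel^{\rm irr}(\phi_b)}{\# Z_b(K)} \le \tau(G) \prod_\fp c_\fp.
\]
\end{theorem}

\begin{proof}
Let $S$ be a large finite set of places containing $\infty$ and the divisors of $N$. For each $\fp$ we choose a function $\Phi_\fp \ge 0$ such that $I_{\Phi_\fp} \ge 1$ on all soluble orbits over $\Omega_\fp$.

For $\fp \notin S$, let $\Phi_\fp$ be the characteristic function of $V(\cO_\fp)$ divided by $\vol G(\cO_\fp)$. This works by Theorem~\ref{thm:integral}. Then \eqref{eqn:jacobian} gives $c_\fp \le \vol G(\cO_\fp)^{-1}$. The product of these volumes converges because $G$ is semisimple, which proves the first statement.

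For $\fp \in S$, let $\Psi \ge 0$ be continuous of compact support and positive on the compact set of Lemma~\ref{lem:compact}. On the stable orbits over $\Omega_\fp$, the function $I_\Psi$ is continuous and bounded away from zero. Consider the function equal to $\Psi/I_\Psi$ on the soluble vectors over $\Omega_\fp$ and to $0$ elsewhere. It is bounded, and its integral is $c_\fp \vol \Omega_\fp$ by \eqref{eqn:jacobian}. By Remark~\ref{rmk:family}, solubility is a locally constant condition over a dense Zariski open subset of $B$, so this function is continuous outside a closed set of measure zero. Let $\Phi_\fp$ be a continuous majorant of compact support whose integral is at most $(c_\fp + \epsilon) \vol \Omega_\fp$.

Put $\Phi = \prod \Phi_\fp$. Scaling by $X$ preserves solubility at $\infty$: by \eqref{eqn:actions}, the substitution $w \mapsto X^{h/n} w$ identifies $\phi_b$ with $\phi_{X \cdot b}$. Unfolding the integral and using Corollary~\ref{cor:selmer}, we get
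\[
\sum_{b \in \cF(X)} \frac{\#\Sel^{\rm irr}(\phi_b)}{\# Z_b(K)} \le \int_{G(K) \backslash G(\adele)} \Theta_X(g) \, dg.
\]
Also, $\#\cF(X) \sim X^{d \dim V} \vol \prod_\fp \Omega_\fp$. So Theorem~\ref{thm:count} bounds the limit superior by
\[
\tau(G) \prod_{\fp \in S} (c_\fp + \epsilon) \prod_{\fp \notin S} \vol G(\cO_\fp)^{-1}.
\]
Now let $\epsilon$ tend to $0$ and let $S$ grow.
\end{proof}

\section{Examples and applications} \label{sec:examples}

\subsection{Ranks}

Table~\ref{tab:examples} lists some cases of the construction. In each row, any $a \in (\bZ/m)^\times$ and any $j \ge 1$ may be used. The last three rows are the gradings left open in \cite{LR}.

\begin{table}[h]
\centering
\begin{tabular}{l|l|l|l|l|l|l}
$H$ & $m$ & $G$, up to isogeny & $n$ & $\dim A_b$ & $Z_b(\bar{K})$ & $\phi_b$ \\
\hline
$\rA_{2g}$ & 2 & $\SO_{2g+1}$ & $2^j$ & $g \cdot 2^{j-1}$ & $(\bZ/2)^{2g}$ & $1-\zeta_n$\\
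$\rE_6$ & 2 & $\Sp_8$ & $2^j$ & $3 \cdot 2^{j-1}$ & $(\bZ/2)^6$ & $1-\zeta_n$\\
$\rE_8$ & 2 & $\Spin_{16}$ & $2^j$ & $4 \cdot 2^{j-1}$ & $(\bZ/2)^8$ & $1-\zeta_n$\\
$\rE_8$ & 3 & $\SL_9$ & $3^j$ & $4 \cdot 3^{j-1}$ & $(\bZ/3)^4$ & $1-\zeta_n$\\
$\rE_8$ & 5 & $\SL_5 \times \SL_5$ & $5^j$ & $4 \cdot 5^{j-1}$ & $(\bZ/5)^2$ & $1-\zeta_n$\\
$\rE_8$ & 4 & $\Spin_{10} \times \SL_4$ & $2$ & $2$ & $(\bZ/2)^4$ & $2$\\
\hline
$\rE_8$ & 8 & not semisimple & $2$ & $1$ & $(\bZ/2)^2$ & $2$\\
$\rF_4$ & 8 & not semisimple & $4$ & $1$ & $\bZ/2$ & a $2$-isogeny
\end{tabular}
\caption{Some elliptic pairs, over a field containing $\zeta_n$.}
\label{tab:examples}
\end{table}

We check with Lemma~\ref{lem:elliptic} that these pairs are elliptic. For $\rE_8$ and $\rF_4$, the order of $\eta^{-n}$ has a prime factor not dividing $m$, so $\xi$ is a nontrivial $h$th root of unity; and the numbers $d_i - 1$ are prime to $h$. For $\rA_{2g}$ and $\rE_6$, the eigenvalues are $-\eta^{n(d_i-1)}$, where $\eta$ has order $2h$. They differ from $1$ because $h$ is odd in the first case, and because $3$ divides $h$ but no $d_i - 1$ in the second. The column for $Z_b$ follows from the fact that $\Lambda$ is a free $\bZ[\zeta_m]$-module. The last column follows from Proposition~\ref{prop:endo}, or by comparing the two previous columns.

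\begin{theorem} \label{thm:ranks}
Consider one of the first six rows of Table~\ref{tab:examples}, and let $K$ be a number field containing $\zeta_n$. After removing a set of $b$ of density zero, the average size of $\Sel(\phi_b)$ is at most $m + \nu$, where $\nu$ depends only on the grading. For $m = 3$ and $m=5$ we may take $\nu = 1$. The average rank of $A_b(K)$, taken over all $b$, is bounded.
\end{theorem}

\begin{proof}
In each case $\tau(G) = \#\pi_1(G) = m$. Up to an isomorphism of the target, $\phi_b$ is an endomorphism. Its determinant on the Lie algebra is a constant $D \in K^\times$ on the open set of Remark~\ref{rmk:family}. Comparing Haar measures on $A_b(K_\fp)$ gives $c_\fp(b) = |D|_\fp^{-1}$, so $\prod c_\fp = 1$.

The geometric monodromy group of $J$ over $B^s$ is the centralizer of $\theta$ in $W$ \cite{springer}. In the six cases, it acts on $Z_b$ through $S_{2g+1}$, $\mathbf{O}^-_6(\bF_2)$, $\mathbf{O}^+_8(\bF_2)$, $\Sp_4(\bF_3)$, $\SL_2(\bF_5)$ and $\Sp_4(\bF_2)$, respectively (see \cite{reeder} for $\rE_8$). These actions are irreducible. By Hilbert irreducibility, $Z_b(K) = 0$ outside a thin set, and there Theorem~\ref{thm:average} bounds the average number of irreducible classes by $m$.

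Next we show that $Z_b$ lies in no proper parabolic subgroup of $G$. If it did, it would lie in a Levi factor and fix a nonzero element of $\fg$. The Lie algebra of $J_b$ meets $\fg$ trivially, so some root of $J_b$ would be trivial on $Z_b$. This root would have the form $(1-\theta)\chi$ for a weight $\chi$. For $m=2$ this is impossible, since no root is twice a weight. For $\rE_8$ and $m \le 5$ it is impossible because $\chi$ has square length at least $2$, and $1-\theta$ multiplies lengths by at least $2\sin(\pi/m) > 1$.

Now we count reducible classes. There are finitely many covers $Y_\lambda \to B^s$ in Lemma~\ref{lem:hessenberg}, and the finite \'etale group scheme $Z$ acts on each. If a twist of $Y_{\lambda,b}$ has a rational point, then so does $(Y_\lambda/Z)_b$. Outside a thin set of $b$, this point lies on a section of $Y_\lambda/Z \to B^s$. The stabilizer in $Z$ of the points above a section is a subgroup stable under monodromy. It is proper by the previous paragraph, so it is trivial. Hence each section defines a $Z$-torsor over $B^s$, and every reducible class is a fiber of one of these torsors. Their number $\nu$ is bounded by the sum of the degrees of the $Y_\lambda$.

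For $m=3,5$, these torsors are trivial. Indeed, the degrees of $\rE_8$ are even, so the action of $\bG_m/\{\pm 1\}$ gives a central element of the geometric fundamental group of $B^s$. It acts by $-1$ on $Z_b$, which has odd order. So $\rH^1(B^s_K; Z) = 0$ and $\nu = 1$.

Finally, $\rank A_b(K) \ll \log \#\Sel(\phi_b)$. By the large sieve, a thin set contains a proportion $O(X^{-\epsilon})$ of $\cF(X)$ for some $\epsilon > 0$ \cite[Chapter 13]{serre}. For every $b \in \cF(X)$, the Selmer classes are unramified outside $N\Delta(b)$ by Corollary~\ref{cor:selmer}. The splitting field of $Z_b$ has bounded degree and discriminant $X^{O(1)}$. So the standard bounds for class numbers and $S$-units give $\log\#\Sel(\phi_b) \ll \log X$, and the thin set does not affect the average rank.
\end{proof}

In the first five rows, $m$ raised to the rank of $A_b(K)$ over $\bZ[\zeta_n]$ is at most $\#\Sel(\phi_b)$. So the bound on the average of this rank is independent of $j$.

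\subsection{Comparison with Jacobians}

Let $H$ have type $\rE_8$. The subregular slice is a $\bG_m$-equivariant family of affine surfaces over $\fc$, namely the versal deformation of the $\rE_8$ singularity, in coordinates of weights $6$, $10$ and $15$. Where $\Delta \ne 0$, its second cohomology is the local system $\Lambda \otimes \bQ_\ell(-1)$ given by $J$ (see \cite{slodowy} and \cite[\S 4]{thorne}).

Let $m \in \{2,3,5\}$ and let $z$ be the coordinate of weight $30/m$. After rescaling $E$, the surface over $b + tE$, for $b \in B$, has the form $z^m = f_b(x,y) + t$. For $b \in B^s$, the curve $f_b(x,y) = 0$ is a smooth projective curve $C_b$ minus one point. Its genus is $4$, $2$ or $1$, respectively \cite[\S 1.2]{LR}. For $m=3$ and $m=5$, these are the genus $2$ curves and elliptic curves that underlie \cite{GS}.

\begin{proposition} \label{prop:jacobian}
Let $K$ be a number field containing $\zeta_m$, let $n=m$, and let $a \equiv -30/m \pmod m$. Then $A_b$ is isogenous to $\Jac(C_b)^{m-1}$ for all $b \in B^s(K)$.
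\end{proposition}

\begin{proof}
The pullback of the slice along $c_b$ is the threefold $\cX \colon z^m - w^m = f_b(x,y)$. The grading is inner, so $\zeta \in \mu_m$ acts on $\fc$ and $J$ as $\zeta^{-1} \in \bG_m$. An isomorphism of local systems is automatically equivariant for the connected group $\bG_m$. So the relevant action of $\mu_m$ on $\cX$ fixes $x$ and $y$ and, by our choice of $a$, scales $z$ and $w$ by the same character.

We compute the $\ell$-adic Euler characteristic with compact supports of $\cX/\mu_m$, as a virtual Galois representation, in two ways. Write $\bL = \bQ_\ell(-1)$. First project to the $u$-line. The proof of Theorem~\ref{thm:abelian} identifies $\rH^1(A_b)$ with the weight $1$ part of the first cohomology of the local system $\Lambda \otimes \bQ_\ell$. The special fibers have only rational singularities and contribute even weights. So the weight $3$ part of the Euler characteristic is $-\bL \cdot \rH^1(A_b)$.

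Next project to the $(x,y)$-plane. Where $f_b \ne 0$, the fiber is $\bP^1$ minus $m$ rational points. Where $f_b = 0$, it is a union of $m$ concurrent affine lines. The affine curve $f_b = 0$ has Euler characteristic $\chi = \bL - \rH^1(C_b)$, so the total is
\[
(\bL^2 - \chi)(\bL + 1 - m) + \chi \cdot (m\bL - m + 1) = \bL^3 - (m-1)\bL \cdot \rH^1(C_b).
\]
Hence $\rH^1(A_b)$ and $\rH^1(C_b)^{m-1}$ have the same semisimplification, and we conclude by Faltings' isogeny theorem \cite{faltings}.
\end{proof}

\begin{corollary}
Let $K$ be a number field.
\begin{compactenum}[\rm (a)]
\item If $\zeta_3 \in K$, then the average of $3^{\rank \Jac(C_b)(K)}$ over the genus $2$ curves $C_b$ is at most $4$, after removing a set of density zero.
\item If $n = 2^j$ and $\zeta_n \in K$, then the Jacobians of the curves $w^n = f(x)$, with $f \in \cO_K[x]$ monic and traceless of degree $2g+1$, have bounded average rank.
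\end{compactenum}
\end{corollary}

\begin{proof}
Part (a) follows from Theorem~\ref{thm:ranks} and Proposition~\ref{prop:jacobian}. For (b), take the first row of Table~\ref{tab:examples} and scale $E$ so that $\kappa(b+tE)$ has characteristic polynomial $f(x) - t$. On the $w$-line, $\Lambda \otimes \bQ_\ell$ is the reduced permutation representation on the roots of $f(x) - w^n$, and $\theta$ acts by $-1$. So $\rH^1(A_b)$ is the part of $\rH^1(C_n)$ on which $\iota$ acts by $-1$, in the notation of \S\ref{sec:warmup}. Hence $\Jac(C_n)$ is isogenous to the product of the $A_b$ for the exponents $2, 4, \dots, n$, and Theorem~\ref{thm:ranks} applies to each factor.
\end{proof}

\begin{remark}
Over $\bQ$, the $3$-Selmer average for the curves in (a) is due to Romano and Thorne \cite{RT}. Bhargava, Shankar and Wang \cite{BSW} note that their method extends that result to other fields, given the cusp calculation of \cite{RT}. The case $n=2$ of (b) is in \cite{BG, BSW}. The proofs above use none of the explicit parametrizations or cusp calculations in those papers.
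\end{remark}

\end{document}
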